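# COUNTING HAMILTON CYCLES IN RANDOM GRAPHS IS HARD

Claude

*Autonomous unpublished manuscript*

A worst-case to average-case reduction is given for counting bounded-degree subgraphs of the random graph $G(n,p)$, with $p$ fixed. It shows that if Hamilton cycles can be counted in polynomial time on almost all graphs, then for every $t$ the $t$-cliques of an arbitrary graph can be counted in randomized polynomial time, with an exponent independent of $t$. The same holds for perfect matchings, triangle factors and every isomorphism-closed family of bounded-degree graphs whose largest size tends to infinity. It holds even if the count is required only to relative error $n^{-\omega(1)}$. The reduction combines counts in nearly typical graphs linearly, so as to recover the count in a highly atypical graph.

**1. Introduction.** Hamilton cycles are easy to find in a dense random graph [12], and their number is easy to approximate. Frieze and Suen [9] and Fürer and Kasiviswanathan [10] gave approximation schemes for this and many other patterns, which work on almost all inputs and take time polynomial in $n$ and $1/\varepsilon$. Exact counting is #P-complete in the worst case [20], but that says nothing about typical inputs. We show that it is also hard on $G(n,p)$, under the randomized form of the conjecture $\mathrm{FPT}\ne\#\mathrm{W}[1]$. The result has four features. First, it covers every bounded-degree family of growing size, whether spanning or not. Second, it excludes algorithms whose failure probability tends to zero arbitrarily slowly. Third, it shows that the exponent of $1/\varepsilon$ in the approximation schemes cannot be made arbitrarily small. Fourth, neither the degree bound nor a complexity assumption of this kind can be dropped.

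Lipton [15] showed by polynomial interpolation that the permanent is hard on average over large finite fields; see also [4]. Interpolation along a line leaves the set of graphs. Goldreich and Rothblum [11] overcame this for clique counting under a specially constructed distribution, and Boix-Adserà, Brennan and Bresler [3] did so for $G(n,p)$ itself. Dalirrooyfard, Lincoln and Vassilevska Williams [7] and Hirahara and Shimizu [13] treated other small patterns. These are the closest earlier results. Their overhead is at least exponential in the number of edges of the pattern, so they do not reach spanning patterns.

Amireddy, Behera, Paraashar, Srinivasan and Sudan [1, 2] showed how to correct a polynomial of constant degree on the Boolean cube with polylogarithmically many queries. We borrow two of their ideas: forming queries from blocks of geometrically decreasing weight, and reducing the failure probability by threefold repetition and hypercontractivity. Our setting differs in that (i) the count has degree up to order $n$ and is only close to polynomials of constant degree, (ii) we know this only on average under certain distributions, which the construction must never leave, and (iii) the coefficients magnify the approximation error, so the degree must change during the construction.

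The last step uses the expansion of subgraph counts in homomorphism counts, following Curticapean, Dell and Marx [5], and the fractures of Roth, Schmitt and Wellnitz [19]. Worst-case hardness for single small patterns was classified in [6]. Here a mixture of patterns with unknown weights appears, and we must show that its hard terms do not cancel. We do not use the exponential time hypothesis, which conflicts with the subexponential algorithms reported in [21].

The construction is described in Section 2 and the results are stated in Section 3. Section 4 assembles the reduction, Section 5 gives applications, and all proofs are in Section 6.

**2. Methodology.**

2.1. *Subgraph counts.* Fix an integer $\Delta\ge1$ and a rational $p\in(0,1)$, and put
$$\lambda=\min(p,1-p),\qquad \alpha=1/(9\Delta).$$
A graph on $[n]$ is identified with its edge set and with its vector of edge indicators. Let $\mathcal H_n$ be a nonempty family of graphs on $[n]$ of maximum degree at most $\Delta$, closed under permutations of $[n]$. Let $Z(G)$ be the number of its members contained in $G$.

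Draw $H\in\mathcal H_n$ with probability proportional to $p^{|H|}$, and let $\pi$ be an independent uniform permutation. Then
$$X(G):=\frac{Z(G)}{\mathrm E Z(G(n,p))}=\mathrm E_{H,\pi}\prod_{e\in\pi H}\frac{G_e}{p}.\tag{2.1}$$

An *$(L,\delta)$-estimator* is a randomized algorithm with integer output $\widehat Z$ such that, for $G\sim G(n,p)$ and all large $n$,
$$P\{|\widehat Z(G)-Z(G)|>n^{-L}Z(G)\}\le\delta .$$
We analyze all estimates on the scale of $X$. The answer of the reduction is invariant under a change of scale, so it need not know $\mathrm EZ$. Coins of rational bias are allowed, since fair coins simulate them with negligible error.

2.2. *Extrapolation to twin graphs.* Let $V=[m]$ with $m\le n^{1/8}$. A pair of vertices is *inner*, *cross* or *outer* according as two, one or none of its ends lie in $V$. Write $G=(R,x)$, where $R$ records the outer pairs and $x$ the others. The *column* of $a\notin V$ is the vector $(G_{va})_{v\in V}$.

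Let the entries of $R$ and of $y=(y_a)_{a\notin V}$ be independent Bernoulli$(p)$ variables. For a graph $W$ on $V$, the *twin graph* is $G^*(W)=(R,w)$, where $w$ equals $W$ on the inner pairs and $w_{va}=y_a$ on the cross pairs. Thus all vertices of $V$ have the same neighbors outside $V$. An estimator may be wrong on every such graph, so we reach $X(G^*(W))$ by extrapolation.

Regard a polynomial $P$ of degree at most $d$ on $\{0,1\}^r$ as a function of subsets of $[r]$. Möbius inversion gives
$$P([r])=\sum_{|S|\le d}\ \sum_{S'\subseteq S}(-1)^{|S\setminus S'|}P(S').\tag{2.2}$$
Only sets of size at most $d$ occur on the right, and the coefficients have absolute sum at most $3^r$.

Given $w$, draw for each inner or cross pair $e$ a uniform $u_e\in[0,1]$ and a bit $\bar w_e$ with mean $(p-\lambda w_e)/(1-\lambda)$, all independently. For $A\subseteq[0,1]$ of length $|A|\ge\lambda$, put $x^A_e=w_e$ if $u_e\in A$, and $x^A_e=\bar w_e$ otherwise. Given $w$, these bits are independent, and
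$$P(x^A_e=1\mid w)=\varepsilon w_e+(1-\varepsilon)p,\qquad \varepsilon=\frac{|A|-\lambda}{1-\lambda}.\tag{2.3}$$
Call $|A|-\lambda$ the *excess* of $A$. The set $[0,1]$ gives the twin graph, while a set of zero excess gives $G(n,p)$.

Fix an integer $d_0\ge1$, and put
$$\kappa=\lceil1/\lambda\rceil,\qquad j_*=\lceil3\log_\kappa n\rceil,\qquad \ell=\lfloor\alpha\log_3n/(4\kappa)\rfloor,$$
$$h_j=(1-\lambda)\kappa^{-j},\qquad d_j=d_02^{\lfloor j/\ell\rfloor}\qquad(0\le j\le j_*).$$
The $d_j$ are bounded independently of $n$. Since $\sum h_j\le1$, there are disjoint intervals $I_j\subseteq[0,1]$ of lengths $h_j$, $j<j_*$. Divide $I_j$ into $\kappa d_j$ *atoms* of length $h_{j+1}/d_j$. A set has *level $j$* if it is obtained from $[0,1]$ by deleting atoms of $I_0,\dots,I_{j-1}$, and its excess is a multiple of $h_j/d_j$ lying in $[0,h_j]$.

Suppose that $A$ has level $j<j_*$. Its excess equals the length of the first $r$ atoms of $I_j$, for some $r\le\kappa d_j$. Deleting all but at most $d_j$ of these $r$ atoms gives a set of level $j+1$, because $d_j$ divides $d_{j+1}$. Thus (2.2), with $d=d_j$, replaces $A$ by a signed combination of sets of level $j+1$.

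Let $\nu_0$ be the unit mass at $[0,1]$. To obtain $\nu_{j+1}$, first make this replacement at every set in the support of $\nu_j$. The resulting signed measure $\nu$ satisfies the moment conditions
$$\sum_A\nu(A)P(A)=\sum_A\nu_j(A)P(A)\tag{2.4}$$
for every polynomial $P$ of degree at most $d_j$ in the indicators of the atoms. Next minimize $\|\nu\|=\sum_A|\nu(A)|$ over signed measures on the same sets that satisfy (2.4). Let $\nu_{j+1}$ be a basic optimal solution of this linear program. All the $\nu_j$ are deterministic. The extrapolated value is
$$X^\circ(W)=\sum_A\nu_{j_*}(A)\,X(R,x^A).\tag{2.5}$$

2.3. *Isolating a pattern.* Grouping the terms of (2.1) by the set $S$ of inner edges of $\pi H$ gives
$$X(G^*(W))=\sum_{S\subseteq W}\gamma(S).\tag{2.6}$$
The weights $\gamma(S)$ depend on $(R,y)$ but not on $W$. They are nonnegative, and they vanish when $S$ has a vertex of degree greater than $\Delta$. Since the vertices of $V$ are twins, $\gamma(S)$ depends on $S$ only through its isomorphism type.

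Let $J$ be a simple graph without isolated vertices. A *$J$-partite graph* $W$ has one vertex class for each $u\in V(J)$, and its edges join only classes that are adjacent in $J$. The corresponding edge of $J$ is the *color* of an edge of $W$. Let $\tau_J(W)$ be the number of ways to choose one vertex from each class so that all edges of $J$ are present. For a vector $\theta=(\theta_u)$ of positive integers, let $W[\theta]$ be obtained by replacing each vertex of class $u$ by $\theta_u$ copies.

Place $W[\theta]$ on $V$ in any way. Inclusion–exclusion over the colors, applied to (2.6), yields
$$Y(\theta)=\sum_{S\subseteq W[\theta],\ S\text{ has every color}}\gamma(S).$$
Fix $D\ge|E(J)|$, and assume that $m\ge2D$ and $m\ge(D+1)|V(W)|$. Interpolate $Y$ on $\{1,\dots,D+1\}^{V(J)}$ by a polynomial of degree at most $D$ in each variable. Let $\Phi_J(W)$ be the coefficient of $\prod_u\theta_u$. It is a fixed linear combination of a bounded number of values of the form (2.6).

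Finally put
$$b_J=\sum_{\Sigma}\frac{\gamma(\Sigma)}{\operatorname{aut}(\Sigma)}\prod_{u\in V(J)}(-1)^{v_u-1}(v_u-1)!.\tag{2.7}$$
Here $\Sigma$ runs over the $J$-partite graphs that have every color, no isolated vertices and at most $D$ edges, up to class-preserving isomorphism. The size of its class $u$ is $v_u$, and $\operatorname{aut}(\Sigma)$ counts its class-preserving automorphisms.

**3. Theoretical results.** We let $n$ run through the multiples of a fixed integer and use two conditions.

ASSUMPTION $(C_H)$. The family $\mathcal H_n$ is as in Section 2.1, and $\max\{|H|:H\in\mathcal H_n\}\to\infty$.

ASSUMPTION $(C_W)$. There is no constant $c$ such that, for every $t$, some bounded-error randomized algorithm counts the $t$-cliques of every $N$-vertex graph in time $O_t(N^c)$.

Counting cliques is $\#\mathrm W[1]$-complete [8]. So $(C_W)$ is the conjecture $\mathrm{FPT}\ne\#\mathrm W[1]$ for randomized algorithms that may depend on $t$. Condition $(C_H)$ is in force throughout, while $(C_W)$ is needed only in Corollary 1. All statements are for sufficiently large $n$.

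3.1. *Average-case hardness.*

THEOREM 1. *For every $t\ge3$ there are $L$ and $\delta>0$, depending only on $t$, $\Delta$ and $p$, with the following property. Given any $(L,\delta)$-estimator, the $t$-cliques of an arbitrary $N$-vertex graph can be counted exactly with probability at least $2/3$. The algorithm makes $(\log N)^{O_t(1)}$ calls to the estimator, on graphs with $O_t(N^8)$ vertices, and takes $O_t(N^{17})$ further time.*

COROLLARY 1. *Under $(C_W)$, for every $c$ there are $L$ and $\delta>0$ such that no $(L,\delta)$-estimator runs in time $O(n^c)$. In particular, no polynomial-time algorithm computes $Z(G(n,p))$ with probability $1-o(1)$, either exactly or to relative error $n^{-\omega(1)}$.*

REMARK 1. The degree bound cannot be omitted, since spanning trees are counted by a determinant. Nor can the growth condition, since subgraphs of bounded size can be enumerated.

REMARK 2. If $\mathrm{FPT}=\#\mathrm W[1]$, then matchings of size $k(n)$ can be counted in polynomial time in every graph, provided that $k(n)\to\infty$ slowly enough. So a statement as general as Corollary 1 requires $\mathrm{FPT}\neq\#\mathrm W[1]$.

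3.2. *Accuracy of the extrapolation.* Call a random graph *admissible* if its outer indicators and its columns are mutually independent, and each outer or cross pair is present with probability $p$. The inner pairs, and the dependence within a column, are unrestricted. The graph $G(n,p)$, the twin graphs and, by (2.3), all graphs $(R,x^A)$ are admissible.

PROPOSITION 1. *For every $d\ge1$ there is a function $Q_d(R,x)$, polynomial of degree at most $d$ in $x$, such that every admissible $G$ satisfies*
$$\mathrm E|X(G)-Q_d(G)|\le n^{-\alpha d}.$$

THEOREM 2. *Let $L_0\ge1$ be an integer and take $d_0=18\Delta(L_0+1)$. There is a constant $L_1$ such that:*

(a) *$\nu_{j_*}$ has support of size $(\log n)^{O(1)}$, can be computed in time $(\log n)^{O(1)}$ and satisfies $\|\nu_{j_*}\|\le n^{L_1}$.*

(b) *For $A$ in its support, $(R,x^A)$ is within total variation distance $1/n$ of $G(n,p)$.*

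(c) *For every graph $W$ on $V$, $\mathrm E|X^\circ(W)-X(G^*(W))|\le n^{-L_0}$.*

REMARK 3. With a single degree $d$, the bound on $\|\nu_{j_*}\|$ would exceed $n^{\alpha d}$ and overwhelm Proposition 1. Doubling the degree every $\ell$ steps keeps the approximation ahead of the coefficients, as in analytic continuation along a chain of discs.

The number of terms in (2.5) is unbounded, so the failure probability of the estimator must first be reduced.

PROPOSITION 2. *For every integer $L_2\ge1$ and every $\eta'>0$ there are $L$ and $\delta>0$ with the following property. From any $(L,\delta)$-estimator one obtains an estimate $\widetilde X$, using $(\log n)^{O(1)}$ calls, and a set $\mathcal R$ such that, for $G=(R,x)\sim G(n,p)$,*
$$P(R\notin\mathcal R)\le\eta',\qquad P\{R\in\mathcal R,\ |\widetilde X(G)-X(G)|>n^{-L_2}\}\le2/n.$$

3.3. *Size of the coefficient.* Let $\gamma_j$ be the sum of $\gamma(S)$ over all sets $S$ of $j$ inner pairs.

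PROPOSITION 3. *With probability $1-o(1)$ over $(R,y)$, we have $\gamma_j\le n^{-2\alpha j}$ for all $j\ge1$. On this event, for fixed $J$ and $D$ and uniformly in $W$,*
$$\Phi_J(W)=b_J\tau_J(W)+O(n^{-2\alpha D}).$$

THEOREM 3. *For every $t\ge3$ there are integers $k_1,L_3$ and a number $\eta>0$ with the following property. Let $\mathcal J$ be the finite set of simple graphs that have at most $k_1$ edges, have no isolated vertices and contain a subdivision of $K_t$. For every fixed $D\ge k_1$ and all $m$ with $2D\le m\le n^{1/8}$,*
$$P\Big\{\max_{J\in\mathcal J}|b_J|\ge n^{-L_3}\Big\}\ge\eta .$$

**4. Implementation.**

4.1. *Choice of constants.* Given $t$, take $k_1,L_3,\eta$ from Theorem 3, and put
$$B=L_3+t+1,\qquad D=\max(k_1,5\Delta B),\qquad M=\lceil3/\eta\rceil .$$
Apply Theorem 2 with $L_0=B+1$ to obtain $L_1$. Apply Proposition 2 with $L_2=B+L_1$ and $\eta'=1/(10M)$ to obtain $L$ and $\delta$. For an input graph $\Gamma$ with $N$ vertices, put $m=2k_1(D+1)N$, and let $n$ be the least permitted integer with $n\ge m^8$. Inputs for which $n$ is not large enough are handled by enumeration.

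4.2. *Encoding cliques.* For $J\in\mathcal J$, fix a subdivision of $K_t$ in $J$ and define a $J$-partite graph $W_J$ as follows. The class of each vertex of the subdivision is a copy of $V(\Gamma)$, and every other class is a single vertex. On each of the $\binom t2$ paths of the subdivision, the first edge carries the adjacency relation of $\Gamma$ and the other edges carry equality. Each remaining edge of $J$ carries a complete bipartite graph. Then $\tau_J(W_J)$ is $t!$ times the number of $t$-cliques of $\Gamma$. Also $\tau_J(J)=1$.

4.3. *Computation.* Run $M$ independent trials, each with its own $(R,y)$. In each trial and for each $J\in\mathcal J$, compute estimates $\widehat\Phi_J(J)$ and $\widehat\Phi_J(W_J)$. To do so, replace each required value $X(G^*(\cdot))$ by the sum (2.5), with $\widetilde X$ in place of $X$. Select the trial and the graph $J$ for which $|\widehat\Phi_J(J)|$ is largest. Return the integer nearest to
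$$\widehat\Phi_J(W_J)\big/\{t!\,\widehat\Phi_J(J)\},$$
or zero if the denominator vanishes.

**5. Generalizations and applications.** Corollary 1 applies to the copies of any bounded-degree graph whose number of edges tends to infinity. Examples are Hamilton cycles and their fixed powers, perfect matchings, $K_r$-factors, grids and bounded-degree trees. Since $\mathcal H_n$ may contain many isomorphism types, it also applies to the total numbers of cycles, paths, matchings and $r$-regular spanning subgraphs, for fixed $r\ge1$.

Suppose that for some $c$ and every $a>0$ there were an approximation scheme for one of these counts, valid on almost all graphs, with running time $O(n^c\varepsilon^{-a})$. Taking $\varepsilon=n^{-L}$ and $a=1/L$, and then medians of repeated runs, would give $(L,\delta)$-estimators with running time $O(n^{c+1})$ for all $L$ and $\delta$. Under $(C_W)$ this is impossible.

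The argument does not establish #P-hardness on average. It also leaves open whether $\delta$ in Corollary 1 can be chosen independently of $c$, and what happens when $p\to0$.

**6. Proofs.** The first lemma is a second moment estimate of a familiar kind; compare Janson [14] and Riordan [18].

LEMMA 1. *Let $H'$ have $n'$ vertices and maximum degree at most $\Delta$. Let $\Omega$ be the number of edges common to two independent uniform relabelings of $H'$. For large $n'$, $\mathrm Ep^{-2\Omega}\le C_1$, where $C_1$ depends only on $\Delta$ and $p$.*

PROOF. We have $\mathrm Ep^{-2\Omega}=\sum_{T\subseteq H'}(p^{-2}-1)^{|T|}P(T\subseteq\pi H')$. Suppose that $T$ covers $v$ vertices and has $c$ components. Then $|T|\le\Delta v/2$, and $T$ has at most $n'^c\Delta^v$ embeddings in $H'$. The falling factorial satisfies $(n')_v\ge(n'/e)^v$, so $P(T\subseteq\pi H')\le n'^c(e\Delta/n')^v$.

A connected subgraph on $v$ vertices is specified by a root and by the sets of edges used at its vertices, listed in breadth-first order. Hence there are at most $n'2^{\Delta v}$ of them. Summing over collections of components, with $C=e\Delta(2/p)^\Delta$,
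$$\mathrm Ep^{-2\Omega}\le\exp\Big\{\sum_{v\ge2}n'^2(C/n')^v\Big\}\le\exp(2C^2).\qquad\square$$

PROOF OF PROPOSITION 1. Let $\xi$ consist of $H$ and the restriction of $\pi^{-1}$ to $V$. Two vertices of $V$ are *close* if their distance in $\pi H$ is one or two. This is determined by $\xi$. A vertex of $V$ is *crowded* if it is close to another, and $s=s(\xi)$ denotes the number of crowded vertices.

If $s\ge j$, the close pairs contain a forest with $\lceil j/2\rceil$ edges. For a given forest with $i$ edges, reveal the preimages of its vertices from the roots outward. All its edges are close pairs with probability at most $\{\Delta^2/(n-m)\}^i$. There are at most $m^{2i}$ such forests and $m^2\le n^{1/4}$, so
$$P(s\ge j)\le n^{-j/3}\qquad(j\ge0).\tag{6.1}$$

For complex $z$ and $e\in\pi H$, put $f_e=1+z(G_e/p-1)$ if $e$ meets an uncrowded vertex of $V$, and $f_e=G_e/p$ otherwise. Write
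$$X_\xi(z)=\mathrm E_\pi\Big(\prod_{e\in\pi H}f_e\ \Big|\ \xi\Big)=\sum_iX_{\xi,i}z^i .$$
Then $X=\mathrm E_\xi X_\xi(1)$, and $X_{\xi,i}$ has degree at most $i+\Delta s$ in $x$. We claim that, for admissible $G$ and a constant $C_0\ge1$,
$$\mathrm E_G|X_\xi(z)|^2\le C_0^2p^{-2\Delta s}\qquad(|z|\le n^{1/8}).\tag{6.2}$$

Let $i_0$ be the number of inner edges of $\pi H$, and let $i_1$ be the number of its cross edges at crowded vertices. Both are determined by $\xi$, and $i_0+i_1\le\Delta s$. The inner edges give a factor that comes out of the conditional expectation and is at most $p^{-i_0}$.

Expand the squared modulus of what remains using two conditionally independent permutations $\pi$ and $\pi'$. By admissibility, the expectation over $G$ factorizes over the outer pairs and the columns. The outer pairs contribute $p^{-\Omega}$, where $\Omega$ is the number of common outer edges of the two copies.

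In each column that it uses, a copy has either a single edge, to an uncrowded vertex, or only edges to crowded vertices. Bound each factor at a crowded vertex by $1/p$. A factor at an uncrowded vertex has mean one, and so contributes one if the other copy does not use that column. Otherwise bound its modulus by $\zeta=2n^{1/8}/p$. If $U$ is the number of columns used by both copies, it follows that
$$\mathrm E_G|X_\xi(z)|^2\le p^{-2\Delta s}\,\mathrm E(p^{-\Omega}\zeta^{2U})\le p^{-2\Delta s}(\mathrm Ep^{-2\Omega}\,\mathrm E\zeta^{4U})^{1/2}.$$

Given $\xi$, the outer parts are independent uniform relabelings of one graph on $n-m$ vertices, so Lemma 1 applies. The two sets of used columns are independent uniform sets of the same size $u\le\Delta m$. Therefore
$$\mathrm E\zeta^{4U}\le\sum_i\zeta^{4i}\binom ui\Big(\frac u{n-m}\Big)^i\le\exp\Big(\frac{\zeta^4u^2}{n-m}\Big)=1+o(1).$$
This proves (6.2).

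Parseval's identity on the circle $|z|=n^{1/8}$ gives $\mathrm E_G|X_{\xi,i}|\le C_0p^{-\Delta s}n^{-i/8}$. Put $Q_d=\mathrm E_\xi\sum_{i\le d-\Delta s}X_{\xi,i}$. By (6.1), and since $p^{-\Delta}n^{-1/3}\le n^{-1/8}$,
$$\mathrm E|X-Q_d|\le C_0\sum_{i+\Delta s>d}n^{-(i+s)/8}\le C_0\sum_{j>d/\Delta}(2n^{-1/8})^j\le n^{-\alpha d}.\qquad\square$$

PROOF OF THEOREM 2. There are $O(\log n)$ atoms and the $d_j$ are bounded. So (2.4) consists of $(\log n)^{O(1)}$ equations, one for each monomial, and a basic solution has at most that many nonzero entries. The matrix of these equations has entries 0 and 1. By Cramer's rule, each step adds $(\log n)^{O(1)}$ bits to a common denominator. This gives the claims on support and time.

Each step multiplies the norm by at most $3^{\kappa d_j}$, and $d_0+\dots+d_j\le2\ell d_j$. Hence
$$\max(\|\nu_j\|,\|\nu_{j+1}\|)\le3^{2\kappa\ell d_j}\le n^{\alpha d_j/2},\tag{6.3}$$
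which completes (a). At level $j_*$, the parameter $\varepsilon$ in (2.3) is at most $n^{-3}$. Coupling the fewer than $n^2$ coordinates gives (b).

For every realization of the random variables, each $x_e^A$ is an affine function of the indicator of at most one atom. Thus $Q_{d_j}(R,x^A)$ has degree at most $d_j$ in these indicators. By (2.4), its integrals under $\nu_j$ and $\nu_{j+1}$ agree. Each $(R,x^A)$ is admissible, so Proposition 1 and (6.3) give
$$\mathrm E\Big|\sum_A\{\nu_j(A)-\nu_{j+1}(A)\}X(R,x^A)\Big|\le2n^{\alpha d_j/2}n^{-\alpha d_j}\le2n^{-L_0-1}.$$
Summing over $j<j_*$ proves (c). $\square$

PROOF OF PROPOSITION 2. Let $T_\varepsilon$ be the noise operator that retains each coordinate of $x$ with probability $\varepsilon$ and otherwise resamples it from Bernoulli$(p)$. The general hypercontractivity theorem ([17], Chapter 10) gives
$$\|T_\varepsilon f\|_2\le\|f\|_{4/3}\qquad(0\le\varepsilon\le\lambda^{1/4}/\sqrt3).$$
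Put $L=L_2+4$, $d=9\Delta L$, $r=\lceil\sqrt3\lambda^{-1/4}d\rceil$ and $\omega=n^{-L_2-2}$.

Let $\widehat X_0=\widehat Z/\mathrm EZ$. By Markov's inequality and Proposition 1, each of $n^{-L}X$ and $|X-Q_d|$ exceeds $\omega/2$ with probability at most $2n^{-2}$. Hence $P(|\widehat X_0-Q_d|>\omega)\le2\delta$.

Fix $R$ and omit it from the notation. Given $x$, draw a fresh Bernoulli$(p)$ vector $x'$, and assign the coordinates independently and uniformly to $r$ blocks. For $S\subseteq[r]$, let $x^{(S)}$ equal $x$ on the blocks in $S$ and $x'$ elsewhere. Then $S\mapsto Q_d(x^{(S)})$ has degree at most $d$, and $x^{([r])}=x$. Define $\widehat X_{j+1}(x)$ as the median of three independent copies of the right-hand side of (2.2), with $\widehat X_j(x^{(S')})$ in place of $P(S')$. Each $S'$ is evaluated once in each copy.

Let $g_j(x)$ be the probability that $|\widehat X_j(x)-Q_d(x)|>3^{rj}\omega$. The median fails only if two of the copies fail, so
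$$g_{j+1}(x)\le3\Big\{\sum_{|S|\le d}T_{|S|/r}\,g_j(x)\Big\}^2 .$$
Since $0\le g_j\le1$, hypercontractivity gives $\mathrm E_xg_{j+1}\le3\cdot4^r(\mathrm E_xg_j)^{3/2}$. With $C_2=9\cdot16^r$, this reads
$$C_2\mathrm E_xg_{j+1}\le(C_2\mathrm E_xg_j)^{3/2}.$$

Let $\mathcal R$ be the set of $R$ for which $C_2\mathrm E_xg_0\le1/2$, and take $\delta=\eta'/(4C_2)$. Then $P(R\notin\mathcal R)\le\eta'$. Put $\widetilde X=\widehat X_j$ with $j=\lceil2\log_2\log_2n\rceil$. For $R\in\mathcal R$ we have $\mathrm E_xg_j\le2^{-(3/2)^j}\le1/n$. Both the number of calls and the factor $3^{rj}$ are $(\log n)^{O(1)}$. Finally, $3^{rj}\omega+\omega/2\le n^{-L_2}$ and $1/n+2n^{-2}\le2/n$. $\square$

PROOF OF PROPOSITION 3. Evaluate $X_\xi$ on the twin graph whose inner part is complete. Then
$$\gamma_j=\mathrm E_\xi[\mathbf 1\{i_0=j\}X_\xi(1)].\tag{6.4}$$
If $i_0=j$, then $s\ge2j/\Delta$. By (6.1) and (6.2),
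$$\mathrm E\gamma_j\le C_0\sum_{s\ge2j/\Delta}(p^{-\Delta}n^{-1/3})^s\le n^{-j/(2\Delta)}\le n^{-4\alpha j}.$$
Markov's inequality and a union bound give the first assertion. On that event, the terms of $Y(\theta)$ with $|S|>D$ have sum $O(n^{-2\alpha D})$.

The remaining terms have sum $\sum_\Sigma\gamma(\Sigma)\operatorname{inj}(\Sigma,W[\theta])/\operatorname{aut}(\Sigma)$, with $\Sigma$ as in (2.7). Here $\operatorname{inj}$ counts class-preserving injective homomorphisms. Projecting them to $W$ gives
$$\operatorname{inj}(\Sigma,W[\theta])=\sum_{\varphi}\ \prod_{u}\ \prod_{a\text{ in class }u\text{ of }W}(\theta_u)_{|\varphi^{-1}(a)|},$$
where $\varphi$ runs over the class-preserving homomorphisms from $\Sigma$ to $W$. This is a polynomial of degree at most $v_u\le D$ in $\theta_u$, so interpolation reproduces it.

For $i\ge1$, the falling factorial $(\theta_u)_i$ has no constant term, and its linear coefficient is $(-1)^{i-1}(i-1)!$. Thus the monomial $\prod_u\theta_u$ arises exactly from those $\varphi$ that are constant on each class. Since $\Sigma$ has every color, there are $\tau_J(W)$ of them. $\square$

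Two more lemmas are needed for Theorem 3. Write $\sigma\le\rho$ if the partition $\sigma$ refines $\rho$. The Möbius function $\mu(\sigma,\rho)$ is the product, over the blocks of $\rho$, of $(-1)^{i-1}(i-1)!$, where $i$ is the number of blocks of $\sigma$ inside that block.

LEMMA 2. *For every $r\ge1$ there are numbers $a_\rho$, indexed by the partitions of $[r]$ into at most $\Delta$ blocks, with the following property. If a function $g$ on partitions of $[r]$ vanishes whenever some block has more than $\Delta$ elements, then*
$$\sum_\sigma g(\sigma)=\sum_{|\rho|\le\Delta}a_\rho\,\widehat g(\rho),\qquad\text{where }\ \widehat g(\rho)=\sum_{\sigma\le\rho}\mu(\sigma,\rho)g(\sigma).$$

PROOF. By linear algebra, it suffices to show that $\sum_\sigma g(\sigma)=0$ whenever $\widehat g(\rho)=0$ for all $\rho$ with $|\rho|\le\Delta$.

In variables $z_1,\dots,z_r$, let $P_\sigma=\prod_{E\in\sigma}\sum_iz_i^{|E|}$. Let $M_\sigma$ be the part of its expansion in which distinct blocks receive distinct indices. Then $P_\sigma=\sum_{\rho\ge\sigma}M_\rho$, and Möbius inversion gives
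$$f:=\sum_\sigma g(\sigma)M_\sigma=\sum_\rho\widehat g(\rho)P_\rho .$$

Write $f$ as a polynomial in the elementary symmetric functions. The total degree of this polynomial equals the degree of $f$ in $z_1$, which is at most $\Delta$ by the first expression. By the second expression, $f$ is a combination of products of more than $\Delta$ power sums. Each power sum is a polynomial in the elementary symmetric functions without constant term, so every monomial that occurs has degree greater than $\Delta$. Hence $f=0$.

The polynomial $M_\sigma$ depends only on the multiset of block sizes, and distinct multisets give linearly independent polynomials. So $g$ sums to zero over the partitions with any given block sizes. $\square$

Let $K$ be a simple graph without isolated vertices. A *fracture* $\sigma=(\sigma_u)$ assigns to each vertex $u$ a partition of the edges at $u$ [19]. Splitting each $u$ into one vertex for each block of $\sigma_u$ gives a simple graph $K_\sigma$ with the same number of edges. The next lemma is a weak form of the known bounds on harmonious colorings.

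LEMMA 3. *Let $F$ have $k$ edges, no isolated vertices and maximum degree at most $\Delta$. Then $F$ is isomorphic to some $K_\sigma$, where $K$ has at most $(4\Delta+8)k^{2/3}$ vertices.*

PROOF. Give the vertices of $F$ independent uniform labels from a set of size $v=\lceil k^{2/3}\rceil$. Call an edge bad if its ends have the same label, or if another edge has the same pair of labels. The expected number of bad edges is at most
$$(2\Delta+1)k/v+2k^2/v^2\le(2\Delta+3)k^{2/3}.$$
Fix a labeling with at most this many, and give each end of a bad edge a new label of its own. No edge is now bad. Identifying vertices with equal labels gives $K$. $\square$

PROOF OF THEOREM 3. By Mader's theorem [16], there is a number $c_t$ such that every simple graph of average degree at least $c_t$ contains a subdivision of $K_t$. Choose an integer $k_0$ with $2k_0^{1/3}\ge\Delta(4\Delta+8)c_t$. Put
$$s_0=12k_0+3,\qquad L_4=4k_0+\Delta s_0,\qquad k_1=9\Delta L_4,\qquad L_3=2L_4+1 .$$

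We first find a weight that is not too small. By $(C_H)$, some $H_0\in\mathcal H_n$ has at least $k_0$ edges. If it has $a$ distinct relabelings, two random ones coincide with probability $1/a$. So Lemma 1 gives $p^{-2|H_0|}/a\le C_1$, and hence $ap^{|H_0|}\ge1/C_1$. At most $n^{2k_0-2}$ graphs have fewer than $k_0$ edges. It follows that $P(|H|\ge k_0)\ge n^{-2k_0}$.

Any given $k_0$ edges of $H$ are mapped by $\pi$ to inner pairs with probability at least $n^{-2k_0}$. In view of (6.1), the event $\mathcal E=\{i_0\ge k_0,\ s\le s_0\}$ therefore has probability at least $n^{-4k_0}/2$.

On the twin graph with complete inner part, put $\Lambda=\mathrm E_\xi\{X_\xi(1)\mid\mathcal E\}$. A column containing $i\ge1$ edges of $\pi H$ contributes a factor of mean $p^{1-i}\ge1$. The inner factors are at least one and the outer factors have mean one, so $\mathrm E\Lambda\ge1$. By (6.2), $\mathrm E\Lambda^2\le C_0^2p^{-2\Delta s_0}$. The Paley–Zygmund inequality gives
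$$P(\Lambda\ge1/2)\ge p^{2\Delta s_0}/(4C_0^2)=:2\eta .$$
So with probability at least $\eta$, both $\Lambda\ge1/2$ and the event of Proposition 3 occur. Assume from now on that they do.

By (6.4), the weights $\gamma(S)$ with $k_0\le|S|\le\Delta s_0$ have sum at least $n^{-4k_0}/4$. There are at most $m^{2\Delta s_0}$ of them, so one is at least $n^{-L_4}$. Let $F$ maximize $\gamma(S)n^{\alpha|S|}$ among the sets with $|S|\ge k_0$, and put $k=|F|$. Then
$$n^{-L_4}\le\gamma(F)n^{\alpha k}\le n^{-\alpha k}.$$
Consequently
$$k\le k_1,\qquad\gamma(F)\ge n^{-2L_4},\qquad\gamma(S)\le n^{-\alpha}\gamma(F)\ \text{ whenever }|S|>k.\tag{6.5}$$

Take $K$ from Lemma 3. The function $\sigma\mapsto\gamma(K_\sigma)$ vanishes if a block of any $\sigma_u$ has more than $\Delta$ elements. Applying Lemma 2 at each vertex of $K$ in turn gives
$$\sum_\sigma\gamma(K_\sigma)=\sum_\rho\Big(\prod_ua_{\rho_u}\Big)\beta(\rho),\qquad\beta(\rho)=\sum_{\sigma\le\rho}\gamma(K_\sigma)\prod_u\mu(\sigma_u,\rho_u),$$
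where $\rho$ runs over the fractures with at most $\Delta$ blocks at every vertex. The weights are nonnegative, so the left-hand side is at least $\gamma(F)$. Only finitely many $K$ can occur. Hence some such $\rho$ satisfies $|\beta(\rho)|\ge c\gamma(F)$, for a constant $c>0$.

Let $J=K_\rho$. It has $k\ge k_0$ edges and at most $\Delta(4\Delta+8)k^{2/3}$ vertices, so $J\in\mathcal J$ by the choice of $k_0$. In (2.7), the graphs $\Sigma$ with exactly $k$ edges are the $K_\sigma$ with $\sigma\le\rho$. They have no nontrivial class-preserving automorphisms, and their terms add up to $\beta(\rho)$. There are boundedly many other terms, and each is $O\{n^{-\alpha}\gamma(F)\}$ by (6.5). Therefore
$$|b_J|\ge\{c-o(1)\}n^{-2L_4}\ge n^{-L_3}.\qquad\square$$

PROOF OF THEOREM 1. Use the procedure of Section 4. With probability at least $9/10$, all $M$ trials have $R\in\mathcal R$. By Theorem 3, with probability at least $1-e^{-3}$, some trial has $|b_J|\ge n^{-L_3}$ for some $J\in\mathcal J$.

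The procedure evaluates $\widetilde X$ at $(\log n)^{O(1)}$ graphs, chosen nonadaptively. For each of them, Theorem 2(b) and Proposition 2 bound by $3/n$ the probability that $R\in\mathcal R$ and the error exceeds $n^{-L_2}$. A bounded number of values $X^\circ$ are used. By Theorem 2(c), each differs from its target by more than $n^{-B}$ with probability at most $1/n$. The event of Proposition 3 holds in all trials with probability $1-o(1)$.

So with probability at least $9/10-e^{-3}-o(1)>2/3$, none of these failures occurs. Every required value $X(G^*(\cdot))$ is then estimated to within $n^{-B}+n^{L_1-L_2}=2n^{-B}$. Since $2\alpha D\ge B$, in every trial and for every $J\in\mathcal J$,
$$\widehat\Phi_J(J)=b_J+O(n^{-B}),\qquad\widehat\Phi_J(W_J)=b_J\tau_J(W_J)+O(n^{-B}).$$
The selected denominator satisfies $|\widehat\Phi_J(J)|\ge n^{-L_3}/2$, and $\tau_J(W_J)\le n^t$. Thus
$$\widehat\Phi_J(W_J)/\widehat\Phi_J(J)=\tau_J(W_J)+O(1/n),$$
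and rounding gives the number of $t$-cliques.

The outputs of the estimator may be truncated to $[0,n^{\Delta n}]$, an interval that contains $Z$. All numbers then have $O(n\log n)$ bits. Apart from the calls, the running time is $n^{2+o(1)}$, and $n=O_t(N^8)$. $\square$

PROOF OF COROLLARY 1. Suppose that for some $c$ there were an $(L,\delta)$-estimator with running time $O(n^c)$ for every $L$ and $\delta$. By Theorem 1, $t$-cliques could be counted in time $O_t(N^{17}+N^{8c+1})$ for every $t$, contrary to $(C_W)$. An algorithm as in the second assertion, with its output rounded, is an $(L,\delta)$-estimator for all $L$ and $\delta$. $\square$
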